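\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\H{\mathcal H}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\e{\varepsilon}
\def\pa{\partial}
\def\FF{\mathbf F}
\def\MM{\mathbf M}
\def\D{\mathsf D}
\def\G{\mathcal G}
\def\Id{\mathrm{Id}}
\def\spt{\operatorname{spt}}
\def\df{\operatorname{def}}
\def\cc{\subset\subset}
\newcommand\res{\mathbin{\llcorner}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The Meeks--Simon--Yau theorem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the limits of minimizing sequences in an isotopy class of embedded submanifolds of dimension $d\ge3$, for the area and for anisotropic energies satisfying the atomic condition. In every codimension other than two, the limit is locally a finite sum of minimizing cycles. In particular, minimizing the area in an isotopy class of hypersurfaces gives a smooth embedded minimal hypersurface with integer multiplicities, up to a singular set of codimension seven. An example shows that the description fails in codimension two.
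\end{abstract}

\maketitle

\section{Introduction and Main Result}\label{intro}

Given an embedded submanifold $\Sigma$, one can minimize the area among the images of $\Sigma$ under ambient isotopies. Minimizing sequences have limits in the sense of varifolds, and the problem is to decide whether these limits are regular. For surfaces in three-manifolds this was done by Almgren and Simon \cite{AS} and by Meeks, Simon and Yau \cite{MSY}: the limit is a smooth embedded minimal surface with integer multiplicities. Their theorem underlies the Simon--Smith min-max theory \cite{CD}, and an anisotropic version was recently obtained by De Rosa, Halavati and Wang \cite{DHW}.

These proofs cut and exchange two-dimensional discs. To our knowledge no analogue was available in dimension $d\ge3$; the higher dimensional min-max construction of \cite{DT}, for instance, uses a class of deformations larger than isotopies. Here we prove the regularity theorem for hypersurfaces of every dimension $d\ge3$ (Theorem \ref{thm:riem}). We also describe the limits in codimension at least three, and show that codimension two is different (Proposition \ref{p:codim2}).

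The closest results in higher dimension are due to White \cite{W1,W2}, who reduced the minimization of area in a \emph{homotopy} class of maps, for $d\ge3$, to a problem for currents. Approximations of minimizing currents by smooth immersed or embedded submanifolds are studied in \cite{LSW,ABCD}, where the isotopy class is not prescribed. For classes of varifolds closed under deformations, De Rosa \cite{DeR} proved that limits of minimizing sequences are rectifiable, and that they are integral if the first variations along the sequence are bounded. An isotopy class provides no such bound.

We follow the strategy introduced by De Philippis, De Rosa and Ghiraldin \cite{DDG} for the Plateau problem for sets. Comparison maps are limits of isotopies. The limit varifold is stationary and has a lower density bound, so it is rectifiable by the anisotropic Allard theorem of \cite{DDG2}, and only afterwards is its density computed. In \cite{DDG} overlapping sheets are counted once, and the density is one. In an isotopy class they are counted separately, and we have to find out which of them can be removed. We show that this is decided by the intersections with a fine grid, and that for $d\ge3$ these can be changed by isotopies with great freedom.

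\bigskip
We now fix the notation. Throughout, $\Omega\subset\R^n$ is open, $k:=n-d\ge1$, and $G(n,d)$ is the Grassmannian of unoriented $d$-planes. An integrand is a continuous function $F$ on $\Omega\times G(n,d)$ with
\begin{equation}\label{bounds}
0<\lambda\le F\le\Lambda<\infty .
\end{equation}
The energy of a $d$-varifold $V$ in a Borel set $A$ is $\FF(V,A):=\int_{A\times G(n,d)}F\,dV$, and we omit $A$ when it is the whole domain. By a \emph{chain} we mean an integral current, or a flat chain modulo two, with locally finite mass and boundary mass; see \cite{Fed,Fle}. If $T$ is a chain or a submanifold, $|T|$ is the associated varifold and $\FF(T):=\FF(|T|)$. A cycle $T$ in a ball $B$ is \emph{$\FF$-minimizing} if $\FF(T,B)\le\FF(T+\pa R,B)$ for all chains $R$ with the same coefficients and compact support in $B$.

\begin{definition}[Isotopy minimizing sequences]\label{d:min}
A \emph{surface} in an open set $O$ is a smooth embedded $d$-dimensional submanifold without boundary, relatively closed in $O$ and of finite measure. It may be disconnected or non-orientable. We let $\mathfrak D(O)$ be the group of time-one maps of smooth isotopies with compact support in $O$. A sequence of surfaces $\Sigma_j$ in $\Omega$ is \emph{isotopy minimizing} if $\sup_j\FF(\Sigma_j)<\infty$ and
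\begin{equation}\label{min}
\e_j:=\FF(\Sigma_j)-\inf\{\FF(\varphi(\Sigma_j)):\varphi\in\mathfrak D(\Omega)\}\longrightarrow0 .
\end{equation}
\end{definition}

The surfaces $\Sigma_j$ need not be isotopic to each other, and their topology may be unbounded.

If $F$ is $C^1$, the first variation of $\FF$ has the form
\[
\delta_FV(g)=\int\big[\langle d_xF(x,T),g(x)\rangle+B_F(x,T):Dg(x)\big]\,dV(x,T)
\]
for a matrix $B_F(x,T)$ computed in \cite{DDG2}. We call $V$ \emph{$F$-stationary} if $\delta_FV=0$.

\begin{definition}[Atomic condition, \cite{DDG2}]
A $C^1$ integrand satisfies $(AC)$ if, for every $x\in\Omega$ and every probability measure $\mu$ on $G(n,d)$, the kernel of $\int B_F(x,T)\,d\mu(T)$ has dimension at most $n-d$, with equality only when $\mu$ is a Dirac mass.
\end{definition}

This condition is invariant under changes of coordinates. It holds for the area of any Riemannian metric, and for $k=1$ it is equivalent to strict convexity \cite[Theorem 1.3]{DDG2}. We use it only through the following result.

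\begin{theorem}[{\cite[Theorem 1.2]{DDG2}}]\label{thm:rect}
Let $F$ satisfy $(AC)$. If $\delta_FV$ is a Radon measure and the lower $d$-dimensional density of $\|V\|$ is positive $\|V\|$-almost everywhere, then $V$ is rectifiable.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $k\ne2$, and let $F$ be a $C^1$ integrand satisfying \eqref{bounds} and $(AC)$. Let $\{\Sigma_j\}$ be isotopy minimizing in $\Omega$. Then, up to subsequences, $|\Sigma_j|$ converges in $\Omega$ to an $F$-stationary integral varifold $V$. Every point of $\Omega$ is the center of a ball in which
\begin{equation}\label{decomposition}
V=|T^1|+\dots+|T^N|,\qquad N\ge0,
\end{equation}
where each $T^i$ is an $\FF$-minimizing cycle with coefficients in $\Z$ or $\Z_2$.

If $k=1$, then each $T^i$ is the boundary of a set $E^i$ of finite perimeter. These boundaries do not cross: for $i\ne i'$ we have $E^i\subset E^{i'}$ almost everywhere, after possibly replacing one or both sets by their complements.
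\end{theorem}

The proof rests on an exact formula for the infimum in a cube. Let $Q\cc\Omega$ be an open cube with edges parallel to the axes, and let $S$ be a connected surface in $Q$. If $S$ is orientable, we orient it and let $[S]$ be the associated integral cycle in $Q$. Otherwise $[S]$ is the associated cycle modulo two. With the corresponding coefficients, we set
\[
m(S):=\inf\{\FF([S]+\pa R): R\text{ is a $(d+1)$-chain with compact support in }Q\}.
\]

\begin{theorem}\label{thm:formula}
Let $d\ge3$ and $k\ne2$, and let $F$ be a continuous integrand satisfying \eqref{bounds}. If $\Sigma$ is a surface in $Q$ with connected components $S_i$, then
\begin{equation}\label{formula}
\inf\{\FF(\varphi(\Sigma)):\varphi\in\mathfrak D(Q)\}=\sum_i m(S_i).
\end{equation}
\end{theorem}

\begin{remark}
Thus each component can be replaced, independently of the others, by an arbitrary homologous cycle. Knotting, linking and handles can all be confined to a set of negligible area. The idea that for $d\ge3$ the topology can be hidden in a $(d-1)$-skeleton is White's \cite{W1}. What is new is that this can be done by ambient isotopies, including for hypersurfaces, whose sheets cannot pass through each other. The other ingredients are the averaging argument of Federer and Fleming, the flattening map of \cite[Section 2, Step 5]{DDG}, the Helly property of trees, and two classical lemmas of Whitney.
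\end{remark}

\begin{remark}
The statements are local, so they hold on manifolds. A prescribed boundary $H$ is allowed by working in the complement of $H$. We do not study regularity at $H$, nor the cases $d\le2$.
\end{remark}

\section{Proof of Theorem \ref{thm:formula}}\label{s:formula}

We extend $F$ to simple $d$-vectors by $F(x,\xi):=|\xi|F(x,\operatorname{span}\xi)$ and $F(x,0):=0$. For a smooth map $\psi$ and a varifold $W$, the image varifold has energy
\[
\FF(\psi_\#W)=\int F\big(\psi(x),\wedge_dD\psi(x)\,\xi\big)\,dW(x,\xi),
\]
where planes are represented by unit $d$-vectors $\xi$. We write $\xi=\sum_I\xi_Ie_I$ in the standard basis.

Let $\D(O)$ be the set of smooth maps that are $C^1$ limits of elements of $\mathfrak D(O)$ supported in a fixed compact subset of $O$. This set is closed under composition, and by continuity
\begin{equation}\label{closure}
\inf_{\varphi\in\mathfrak D(O)}\FF(\varphi(\Sigma))\le\FF(\psi_\#|\Sigma|)\qquad\text{for all }\psi\in\D(O).
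\end{equation}
A smooth map $\psi$ belongs to $\D(O)$ if it is the identity outside a compact subset of $O$ and $(1-t)\Id+t\psi$ is a diffeomorphism for all $t\in[0,1)$.

We will use two facts from differential topology. In both, $X\subset\R^n$ is open, connected and simply connected.
\begin{itemize}
\item[(W1)] Let $n\ge4$. If two smooth proper embeddings $\R\to X$ agree outside a compact interval, an element of $\mathfrak D(X)$ carries one to the other. Indeed, a generic compactly supported homotopy between them is an isotopy, and it extends to an ambient one; see \cite[Chapters 3 and 8]{Hir}.
\item[(W2)] (Whitney trick, \cite[Theorem 6.6]{Mil}.) Let $d,k\ge3$. Let $A^d$ and $B^k$ be connected, relatively closed, transversal submanifolds of $X$, with $B$ oriented, and let $p\ne q$ be points of $A\cap B$. Assume that $A$ is oriented and $p,q$ have opposite signs, or that $A$ is non-orientable. Then some $\varphi\in\mathfrak D(X)$ makes $\varphi(A)$ transversal to $B$ with $\varphi(A)\cap B=(A\cap B)\setminus\{p,q\}$.
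\end{itemize}
In the non-orientable case of (W2), the arc from $p$ to $q$ in $A$ is chosen so that the signs computed along it are opposite.

\begin{proof}[Proof of Theorem \ref{thm:formula}]
If $\varphi\in\mathfrak D(Q)$, the homotopy formula gives $\FF(\varphi(S_i))\ge m(S_i)$ for each $i$. This proves the inequality $\ge$ in \eqref{formula}. For the converse, assume that $Q=(-1,1)^n$ and fix $\e>0$. Constants denoted by $C$ depend only on $n,\lambda,\Lambda$.

\medskip
\noindent
{\em Step 1: the competitors and the grid.}
Choose chains $R_i$ with compact support in $Q$, only finitely many of them nonzero, such that
\[
\sum_i\FF([S_i]+\pa R_i)\le\sum_im(S_i)+\e .
\]
Let $K\subset Q$ be a compact set that contains their supports and meets each $S_i$ with $R_i\ne0$. For $s<1$ close to $1$, the cube $Q':=(-s,s)^n$ contains $K$ and has the following property: if $R_i\ne0$, then $S_i\cap K$ lies in a single component of $S_i\cap Q'$, which is non-orientable if $S_i$ is. We choose such an $s$ with, in addition,
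\begin{equation}\label{collar}
\H^d(\Sigma\setminus Q')\le\e,\qquad\H^d(\Sigma\cap\pa Q')=0 .
\end{equation}

Let $S_\alpha$ be the components of $\Sigma\cap Q'$. They form a locally finite family in $Q'$. Set $R_\alpha:=R_i$ if $S_\alpha$ is the component just singled out, with the induced orientation if there is one, and $R_\alpha:=0$ otherwise. Define
\[
T_\alpha:=[S_\alpha]+\pa R_\alpha,\qquad W:=\sum_\alpha|T_\alpha| .
\]
Then $W$ is a rectifiable varifold in $Q'$, and
\begin{equation}\label{W}
\FF(W)\le\sum_im(S_i)+\e .
\end{equation}
Let $\theta_\alpha$ be the multiplicity of $T_\alpha$. We take it to vanish outside a rectifiable subset of $Q'$, and to equal the indicator function of $S_\alpha$ outside $K$. Put $\theta:=\sum_\alpha\theta_\alpha$.

For $\delta>0$ and $a\in[0,\delta)^n$, consider the cubical grid with vertices $a+\delta\Z^n$, and let $\G^l$ be its $l$-skeleton. A closed cell is \emph{inner} if it is contained in $Q'$. We take $\delta$ so small that all cells within distance $n\delta$ of $K$ are inner. For a $k$-cell $c$, let $c^*$ be the $d$-dimensional cube of side $\delta$ orthogonal to $c$ and with the same center, and set
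\[
N(c):=\sum_{x\in c}\theta(x).
\]
A surface is \emph{in general position} if, within $\overline{Q'}$, it is transversal to the $k$-cells and misses both $\G^{k-1}$ and $\G^k\cap\pa Q'$.

For almost every $a$ the following statements hold, by Sard's theorem, \eqref{collar} and slicing theory \cite[4.2.26 and 4.3]{Fed}. The surface $\Sigma$ is in general position, and $\theta$ vanishes on $\G^{k-1}$. The intersection numbers $T_\alpha\cdot c$ with inner $k$-cells and $R_\alpha\cdot b$ with $(k-1)$-cells are defined, in $\Z$ or $\Z_2$. For inner $c$ they satisfy
\begin{equation}\label{slices}
T_\alpha\cdot c=[S_\alpha]\cdot c\pm R_\alpha\cdot\pa c,\qquad\sum_\alpha|T_\alpha\cdot c|\le N(c),
\end{equation}
with a sign depending only on the dimensions. We call such an $a$ \emph{generic}.

\begin{lemma}\label{l:match}
For generic $a$ there is $\varphi\in\mathfrak D(Q')$ such that $\varphi(\Sigma)$ is in general position and
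\begin{equation}\label{match}
\#\big(\varphi(\Sigma)\cap c\cap Q'\big)\le N(c)\qquad\text{for every $k$-cell }c .
\end{equation}
\end{lemma}

Cells that are not inner miss $K$, so for them $\Sigma$ already satisfies \eqref{match} with equality. The isotopies below do not change the intersections with these cells. By \eqref{slices}, it is therefore enough to arrange that each inner $k$-cell meets the surface transversally in at most $\sum_\alpha|T_\alpha\cdot c|$ points, none of them on $\G^{k-1}$. We do this in the next two steps.

\medskip
\noindent
{\em Step 2: proof of Lemma \ref{l:match} for $k=1$.}
Since $Q'$ is simply connected, each $S_\alpha$ divides it into two connected open sets. Let $u_\alpha$ be the indicator function of the one whose oriented boundary is $[S_\alpha]$. The graph $\mathcal T$ whose vertices are the components of $Q'\setminus\Sigma$ and whose edges are the $S_\alpha$ is a tree. Its distance is
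\[
d_{\mathcal T}(A,A')=\sum_\alpha|u_\alpha(A)-u_\alpha(A')| .
\]
Each $R_\alpha$ is an integer valued $BV$ function supported in $K$, and $T_\alpha$ is the boundary of $v_\alpha:=u_\alpha+R_\alpha$. On the finite set $P$ of grid vertices in $Q'$, consider the integer valued pseudodistance
\[
\rho(p,q):=\sum_\alpha|v_\alpha(p)-v_\alpha(q)| .
\]
For an inner edge $c=[p,q]$ we have $\rho(p,q)=\sum_\alpha|T_\alpha\cdot c|$.

For $p\in P\setminus K$, let $\ell(p)$ be the component of $Q'\setminus\Sigma$ containing $p$. On $P\setminus K$ we have $v_\alpha=u_\alpha$, and hence
\begin{equation}\label{lip}
d_{\mathcal T}(\ell(p),\ell(q))\le\rho(p,q).
\end{equation}
We extend $\ell$ to $P$, one point at a time, preserving \eqref{lip}. Given a new point $p$, consider the balls of $\mathcal T$ with center $\ell(q)$ and radius $\rho(p,q)$, for the points $q$ already labelled. Any two of them share a vertex, by \eqref{lip} and the triangle inequality for $\rho$. Finitely many pairwise intersecting subtrees of a tree have a common vertex, and we take such a vertex as $\ell(p)$.

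Remove from $Q'$ the edges that are not inner and the points of $P\setminus K$. The remaining open set is connected, contains $P\cap K$, and meets every component of $Q'\setminus\Sigma$. An isotopy with compact support in it can carry any finite list of distinct points to any other list of the same length. We may therefore move $\Sigma$, together with its complementary components, so that $p\in\ell(p)$ for all $p\in P$.

We now treat the inner edges $c=[p,q]$ one after the other. Let $\mathring c$ be the open edge and set
\[
X:=Q'\setminus(\G^1\setminus\mathring c).
\]
This set is connected and simply connected because $n\ge4$. Following the geodesic of $\mathcal T$, we find a smooth path from $p$ to $q$ that crosses the current surface transversally, exactly $d_{\mathcal T}(\ell(p),\ell(q))$ times. We can take it to agree with $c$ near its ends. After a small perturbation it is embedded and its interior lies in $X$. By (W1), an element of $\mathfrak D(X)$ carries this path to $c$.

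Apply this diffeomorphism to the surface. The image meets $c$ transversally in at most $\rho(p,q)$ interior points, and nothing changes near the vertices or the other edges. After finitely many steps we obtain \eqref{match}.

\medskip
\noindent
{\em Step 3: proof of Lemma \ref{l:match} for $k\ge3$.}
We first correct the algebraic intersection numbers. For each $\alpha$ and each $(k-1)$-cell $b$, take $|R_\alpha\cdot b|$ small flat $(d+1)$-discs orthogonal to $b$ and centered at interior points of $b$. Choose them disjoint from each other, from $\Sigma$ and from the other $(k-1)$-cells. In the oriented case, orient them so that their total intersection number with $b$ is $R_\alpha\cdot b$. There are finitely many discs, and they meet only inner cells. Their boundaries are transversal to the $k$-cells and miss $\G^{k-1}$. If $D_\alpha$ is the sum of the discs associated with $\alpha$, then $D_\alpha\cdot b=R_\alpha\cdot b$ for all $b$. By \eqref{slices},
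\begin{equation}\label{algebraic}
([S_\alpha]+\pa D_\alpha)\cdot c=T_\alpha\cdot c\qquad\text{for all inner $k$-cells }c .
\end{equation}

Join the boundary of each disc to the corresponding $S_\alpha$ by an arc in $Q'$. By general position the arcs can be taken disjoint from each other and from $\G^k$, with interiors disjoint from $\Sigma$ and from the discs. Thicken each arc to a thin $(d+1)$-dimensional band. Since the space of $d$-frames in $\R^{n-1}$ is connected, the band can be chosen compatible with the orientations at its two ends.

A band and its disc form a $(d+1)$-disc that meets $\Sigma$ in a $d$-disc of its boundary. Pushing $S_\alpha$ across it is an ambient isotopy in $Q'$ which leaves the other components fixed. It replaces $S_\alpha$ by its connected sum with the boundary sphere of the disc, along a tube that misses $\G^k$. After these isotopies the surface is still in general position, and \eqref{algebraic} gives $[S_\alpha]\cdot c=T_\alpha\cdot c$ for all inner $c$.

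Suppose now that $\#(S_\alpha\cap c)>|T_\alpha\cdot c|$ for some $\alpha$ and some inner $c$. Then $S_\alpha\cap c$ contains two points, of opposite signs if $S_\alpha$ is oriented. Let
\[
X:=Q'\setminus\Big((\G^k\setminus\mathring c)\cup\bigcup_{\beta\ne\alpha}S_\beta\Big).
\]
We have removed a relatively closed, locally finite union of submanifolds of codimension at least $\min\{d,k\}\ge3$. Hence $X$ is connected and simply connected. The manifolds $S_\alpha\cap X$ and $\mathring c\cap X$ are obtained from $S_\alpha$ and $\mathring c$ by deleting discrete sets. So they are connected, and the first is non-orientable if $S_\alpha$ is.

By (W2), an element of $\mathfrak D(X)$ removes the two points. It does not affect the other components or the intersections with the other cells. After finitely many steps $\#(S_\alpha\cap c)=|T_\alpha\cdot c|$ for all $\alpha$ and all inner $c$. This completes the proof of Lemma \ref{l:match}.

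\medskip
\noindent
{\em Step 4: collapsing onto the dual cubes.}
For $w\in(0,\frac14)$ let $g_w$ be a smooth nondecreasing function on $\R$ with
\[
g_w(t+1)=g_w(t)+1,\qquad g_w=\tfrac12\ \text{ on }[w,1-w].
\]
For $l=1,\dots,n$ set $\gamma_l(t):=a_l+\delta g_w((t-a_l)/\delta)$. Then $|\gamma_l(t)-t|\le\delta$. For each fixed $t$, the average of $\gamma_l'(t)$ over $a_l\in[0,\delta)$ equals $1$.

Let $s':=(1+s)/2$, and fix $\chi\in C_c^\infty((-1,1)^{n-1};[0,1])$ equal to $1$ on $[-s',s']^{n-1}$. We require $4\delta<s'-s$ and $\delta\|\nabla\chi\|_\infty\le1$. Let $\zeta_l$ be a smooth cut-off function with $|\zeta_l'|\le8/\delta$ that
\begin{itemize}
\item increases from $0$ to $1$ on an interval $a_l+\delta[i+\frac14,i+\frac12]\subset(-s',-s)$,
\item decreases from $1$ to $0$ on an interval $a_l+\delta[i'+\frac12,i'+\frac34]\subset(s,s')$,
\end{itemize}
where $i,i'\in\Z$, and is locally constant elsewhere. With this choice $\zeta_l'(t)(\gamma_l(t)-t)\ge0$. Therefore $\tilde\gamma_l(t):=t+\zeta_l(t)(\gamma_l(t)-t)$ satisfies $0\le\tilde\gamma_l'\le3+\gamma_l'$.

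Writing $\hat x_l$ for $x$ with its $l$-th coordinate deleted, define
\[
\psi^l(x):=x+\chi(\hat x_l)\big(\tilde\gamma_l(x_l)-x_l\big)e_l,\qquad\psi_w:=\psi^n\circ\dots\circ\psi^1 .
\]
Each $\psi^l$ changes only the $l$-th coordinate and is nondecreasing in it. Hence $\psi^l\in\D(Q)$ and $\psi_w\in\D(Q)$. The matrix $D\psi^l-\Id$ has rank at most one and norm at most $C(1+\gamma_l'(x_l))$. The maps $\psi^1,\dots,\psi^{l-1}$ do not change $x_l$, so
\[
\|\wedge_dD\psi_w(x)\|\le C\prod_{l=1}^n\big(1+\gamma_l'(x_l)\big).
\]
Denote by $\mathbb E$ the average over $a\in[0,\delta)^n$. By \eqref{collar},
\begin{equation}\label{Y}
\begin{gathered}
\MM\big((\psi_w)_\#|\Sigma\setminus Q'|\big)\le CY_w(a),\qquad\mathbb E\,Y_w\le2^n\e,\\
\text{where}\quad Y_w(a):=\int_{\Sigma\setminus Q'}\prod_{l=1}^n\big(1+\gamma_l'(x_l)\big)\,d\H^d .
\end{gathered}
\end{equation}

On $Q'$ we have $\psi_w(x)=(\gamma_1(x_1),\dots,\gamma_n(x_n))$. We claim that, if $\Sigma_*$ is a surface in $Q$ in general position, then for all sufficiently small $w$
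\begin{equation}\label{collapse}
(\psi_w)_\#|\Sigma_*\cap Q'|=\sum_c\#(\Sigma_*\cap c\cap Q')\,|c^*| .
\end{equation}
Indeed, $D\psi_w(x)$ has rank less than $d$ unless at least $d$ coordinates $x_l$ are within $w\delta$ of $a_l+\delta\Z$. By compactness and general position, for small $w$ the part of $\Sigma_*\cap Q'$ where this happens consists of one graph for each point of $\Sigma_*\cap\G^k\cap Q'$. If that point lies on $c$, the graph is defined over a cube of side $2w\delta$ orthogonal to $c$. On the graph, the $k$ coordinates of $\psi_w$ along $c$ are constant and equal to those of the center of $c$. The other $d$ coordinates are monotone functions of one variable, which map the small cube onto $c^*$. Thus the graph contributes exactly $|c^*|$, and \eqref{collapse} follows.

\medskip
\noindent
{\em Step 5: flattening.}
The cubes $c^*$ form a staircase, whose energy exceeds that of $W$ by a bounded factor. To remove this factor we project the staircase onto the tangent planes of $W$. For a smooth map $\Pi$ set
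\[
\Phi_\Pi(x,\xi):=\sum_I|\xi_I|\,F\big(\Pi(x),\wedge_dD\Pi(x)\,e_I\big).
\]
We claim that there is $\Pi\in\D(Q')$, independent of the grid, with $\operatorname{Lip}\Pi\le6$ and
\begin{equation}\label{flat}
\int\Phi_\Pi\,dW\le\FF(W)+\e .
\end{equation}

Fix $\tau\in(0,\frac14)$ and a $d$-plane $T$ with unit $d$-vector $\xi$. Write $y=y'+y''\in T\oplus T^\perp$ and let
\[
\Pi_0(y):=y'+\big(1-\kappa(y')\beta(|y''|)\big)y'' .
\]
Here $\kappa$ and $\beta$ are smooth, take values in $[0,1]$, and have derivatives bounded by $2/\tau$. The function $\kappa$ equals $1$ on $B_{1-2\tau}$ and is supported in $B_{1-\tau}$. The function $\beta$ is nonincreasing, equals $1$ near $0$ and is supported in $[0,\tau)$. Then $\Pi_0\in\D(B_1)$ and $\operatorname{Lip}\Pi_0\le6$.

At points of $T\cap B_{1-2\tau}$, the differential $D\Pi_0$ is the orthogonal projection onto $T$, which sends $e_I$ to $\xi_I\xi$. At these points, for any $x$,
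\begin{equation}\label{identity}
\sum_I|\xi_I|\,F(x,\wedge_dD\Pi_0\,e_I)=\sum_I\xi_I^2\,F(x,\xi)=F(x,\xi).
\end{equation}

At $\|W\|$-almost every $x$, the blow-ups of $W$ converge as varifolds to a positive multiple of a plane $T$. Let $\Pi_{x,r}(y):=x+r\Pi_0((y-x)/r)$, with $\Pi_0$ built on this plane. By \eqref{identity} and \eqref{bounds}, for all small $r$,
\[
\int_{\overline{B_{x,r}}\times G(n,d)}\Phi_{\Pi_{x,r}}\,dW\le(1+C\tau)\,\FF(W,\overline{B_{x,r}}).
\]
By the Vitali--Besicovitch theorem, finitely many disjoint closed balls of this kind, contained in $Q'$, cover all but $\tau$ of the mass of $W$. Let $\Pi$ equal $\Pi_{x,r}$ on each of them and the identity elsewhere. Outside the balls $\Phi_\Pi\le C$, so \eqref{flat} holds when $\tau$ is small.

\medskip
\noindent
{\em Step 6: conclusion.}
Let $c$ be a $k$-cell meeting $Q'$, and let $e_I$ be the $d$-vector of $c^*$. By uniform continuity, for every $x\in c$,
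\[
\FF(\Pi_\#|c^*|)\le\delta^d\Big(F\big(\Pi(x),\wedge_dD\Pi(x)\,e_I\big)+\omega(\delta)\Big),
\]
where $\omega(\delta)\to0$ as $\delta\to0$. For fixed $I$, the union of the $k$-cells orthogonal to $e_I$ is $\{x:x_I\in a_I+\delta\Z^d\}$. The projection $x\mapsto x_I$ has Jacobian $|\xi_I|$ on the plane $\xi$. Hence, by the area formula, the function $Z(a):=\sum_cN(c)\,\FF(\Pi_\#|c^*|)$ satisfies
\[
\mathbb E\,Z\le\int\Phi_\Pi\,dW+C\omega(\delta)\MM(W)\le\FF(W)+2\e ,
\]
provided $\delta$ is small. We fix such a $\delta$.

Let $w$ tend to $0$ along a sequence. By \eqref{Y} and Fatou's lemma, there is a generic $a$ with
\begin{equation}\label{choice}
Z(a)+C\liminf_{w\to0}Y_w(a)\le\FF(W)+2\e+2^nC\e ,
\end{equation}
where $C$ is $6^d\Lambda$ times the constant in \eqref{Y}. For this $a$, take $\varphi$ from Lemma \ref{l:match}. Since $\varphi(\Sigma)\setminus Q'=\Sigma\setminus Q'$, it follows from \eqref{match}, \eqref{Y} and \eqref{collapse} that, for all small $w$,
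\[
\FF\big((\Pi\circ\psi_w\circ\varphi)_\#|\Sigma|\big)\le Z(a)+CY_w(a).
\]
The map $\Pi\circ\psi_w\circ\varphi$ belongs to $\D(Q)$. By \eqref{closure}, \eqref{choice} and \eqref{W}, the infimum in \eqref{formula} is at most $\sum_im(S_i)+(3+2^nC)\e$. As $\e$ is arbitrary, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{bounds} the surfaces $\Sigma_j$ have bounded area. Passing to a subsequence, we may assume that $|\Sigma_j|$ converges to a varifold $V$ in $\Omega$.

\medskip
\noindent
{\em Step 1: $V$ is $F$-stationary.}
Let $\varphi_t$ be the flow of a smooth vector field $g$ with compact support in $\Omega$. The function
\[
(x,\xi)\mapsto F(\varphi_t(x),\wedge_dD\varphi_t(x)\xi)-F(x,\xi)
\]
is continuous with compact support. By \eqref{min}, its integral against $|\Sigma_j|$ is at least $-\e_j$. Its integral against $V$ is therefore nonnegative for every $t\in\R$. Differentiating at $t=0$ gives $\delta_FV(g)=0$.

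\medskip
\noindent
{\em Step 2: small components disappear.}
Fix a cube $Q\cc\Omega$. For a component $S$ of $\Sigma_j\cap Q$, set $\df(S):=\FF(S)-m(S)\ge0$. Theorem \ref{thm:formula} and \eqref{min} give
\begin{equation}\label{deficit}
\sum_S\df(S)\le\e_j .
\end{equation}
We claim that there is $\eta=\eta(n,\lambda,\Lambda)>0$ such that, for all $B_{x,r}\cc Q$,
\begin{equation}\label{small}
\H^d(S\cap B_{x,r})\le\eta r^d\quad\Longrightarrow\quad\H^d(S\cap B_{x,r/2})\le\frac2\lambda\df(S).
\end{equation}
This is the usual isoperimetric argument. Let $v(t):=\H^d(S\cap B_{x,t})$. For almost every $t<r$, the cycle $\pa([S]\res B_{x,t})$ has mass at most $v'(t)$. It bounds a chain $A$ in $\overline{B_{x,t}}$ with $\MM(A)\le C v'(t)^{d/(d-1)}$. The cycle $A-[S]\res B_{x,t}$ bounds in $\overline{B_{x,t}}$, so
\[
\df(S)\ge\lambda v(t)-C\Lambda\,v'(t)^{d/(d-1)} .
\]
If $v(r/2)>2\df(S)/\lambda$, it follows that $(v^{1/d})'\ge c$ almost everywhere in $(r/2,r)$, with $c=c(n,\lambda,\Lambda)>0$. Since $v$ is nondecreasing, $v(r)\ge(cr/2)^d$. Thus \eqref{small} holds for any $\eta<(c/2)^d$.

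\medskip
\noindent
{\em Step 3: $V$ is rectifiable.}
Suppose that $B_{x,r}\cc Q$ and $\|V\|(\overline{B_{x,r}})<\eta r^d$. For large $j$, \eqref{small} applies to all components of $\Sigma_j\cap Q$. Summing and using \eqref{deficit}, we get $\|V\|(B_{x,r/2})=0$. Hence every $x\in\spt\|V\|$ satisfies
\[
\|V\|(\overline{B_{x,r}})\ge\eta r^d\qquad\text{for all small }r .
\]
By Step 1 and Theorem \ref{thm:rect}, $V$ is rectifiable.

\medskip
\noindent
{\em Step 4: the decomposition.}
Fix $B_{x,r}\cc Q$ and put $B:=B_{x,r/2}$. The number of components $S$ of $\Sigma_j\cap Q$ with $\H^d(S\cap B_{x,r})>\eta r^d$ is bounded uniformly in $j$. Along a further subsequence there are exactly $N$ of them, $S_j^1,\dots,S_j^N$, and the coefficient group of $[S^i_j]$ does not depend on $j$. By the compactness theorems for varifolds and for chains, we may also assume that
\[
|S_j^i|\to V^i,\qquad[S_j^i]\to T^i\qquad\text{in }Q,
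\]
the latter locally in the flat norm. Each $T^i$ is a rectifiable cycle. By \eqref{deficit} and \eqref{small}, the other components have total area at most $2\e_j/\lambda$ in $B$. Therefore
\begin{equation}\label{sum}
V=V^1+\dots+V^N\qquad\text{in }B .
\end{equation}

Since $V^i\le V$ in $Q$, Step 3 shows that $V^i$ is rectifiable. Lower semicontinuity of mass gives $\|T^i\|\le\|V^i\|$. Two rectifiable sets have the same tangent planes almost everywhere on their intersection, so
\begin{equation}\label{below}
|T^i|\le V^i\qquad\text{as varifolds}.
\end{equation}

\medskip
\noindent
{\em Step 5: $V^i=|T^i|$ in $B$, and $T^i$ is minimizing.}
We drop the index $i$ from $S^i_j$ and $T^i$. Let $R$ be a chain with compact support in $B$. By flat convergence we can write
\[
[S_j]-T=A_j+\pa Z_j\quad\text{in }B_{x,r},\qquad\|A_j\|(B_{x,r})+\|Z_j\|(B_{x,r})\to0 .
\]
For almost every $t<r/2$ we have
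\[
\pa(Z_j\res B_{x,t})=(\pa Z_j)\res B_{x,t}+L_j ,
\]
where the slices $L_j$ satisfy $\liminf_j\MM(L_j)=0$, by the slicing inequality and Fatou's lemma. Take such a $t$ with $\spt R\subset B_{x,t}$. Then
\[
[S_j]+\pa(R-Z_j\res B_{x,t})=[S_j]\res(Q\setminus B_{x,t})+(T+\pa R+A_j)\res B_{x,t}-L_j
\]
is a competitor in the definition of $m(S_j)$. By \eqref{deficit},
\[
\FF(S_j,B_{x,t})\le\FF(T+\pa R,B_{x,t})+\Lambda\|A_j\|(B_{x,r})+\Lambda\MM(L_j)+\e_j .
\]
Letting $j\to\infty$ along a subsequence and then $t\uparrow r/2$, we obtain
\begin{equation}\label{above}
\FF(V^i,B)\le\FF(T^i+\pa R,B).
\end{equation}
With $R=0$, \eqref{below} and \eqref{above} give $V^i=|T^i|$ in $B$, because $F>0$. With general $R$, \eqref{above} then says that $T^i$ is $\FF$-minimizing in $B$. Together with \eqref{sum}, this proves \eqref{decomposition}. In particular $V$ is integral.

Finally, let $k=1$. Then $[S^i_j]$ is the boundary in $Q$ of an open set $E^i_j$. Along a subsequence these sets converge in $L^1$ to a set $E^i$ with boundary $T^i$. For $i\ne i'$, the hypersurfaces $S^i_j$ and $S^{i'}_j$ are connected and disjoint, so one side of the first is contained in one side of the second. The sides in question are the same for infinitely many $j$, and the inclusion passes to the limit.
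\end{proof}

\section{Solution of the Plateau problem in an isotopy class}\label{s:plateau}

Let $M$ be a closed smooth Riemannian manifold of dimension $n$, let $H\subset M$ be a closed set, possibly empty, and let $\Sigma$ be a surface in $M\setminus H$. Consider the problem
\begin{equation}\label{problem}
m_0:=\inf\{\H^d(\varphi(\Sigma)):\varphi\in\mathfrak D(M\setminus H)\}.
\end{equation}
We call a point \emph{regular} for a varifold if, near that point, the varifold is an integer multiple of a smooth embedded submanifold. The remaining points of the support form the \emph{singular set}.

\begin{theorem}\label{thm:riem}
Let $d\ge3$, and let $V$ be the varifold limit in $M\setminus H$ of a minimizing sequence for \eqref{problem}.
\begin{itemize}
\item[(i)] If $d=n-1$, then $V$ is a stationary integral varifold whose singular set has Hausdorff dimension at most $n-8$, and is empty if $n\le7$. In particular, if $H=\emptyset$ and $4\le n\le7$, then
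\[
V=\sum_{l=1}^Lm_l|\Gamma_l|,\qquad m_0=\sum_{l=1}^Lm_l\H^d(\Gamma_l),
\]
where $L\ge0$, the $m_l$ are positive integers, and the $\Gamma_l$ are disjoint closed smooth embedded minimal hypersurfaces.
\item[(ii)] If $d=n-1$ and the area is replaced by a smooth, even, uniformly elliptic integrand, then the singular set of $V$ has $\H^{n-3}$ measure zero.
\item[(iii)] If $d\le n-3$, then $V$ is locally a finite sum of area minimizing cycles. The singular set of each of them has Hausdorff dimension at most $d-2$.
\end{itemize}
\end{theorem}

\begin{proof}
In a small chart the sequence is isotopy minimizing for an integrand satisfying \eqref{bounds} and $(AC)$, so Theorem \ref{thm:main} applies.

In cases (i) and (ii), $V$ is locally a finite sum of minimizing boundaries that do not cross. Each of them is smooth outside a relatively closed set. For the area this set has dimension at most $n-8$, and is empty if $n\le7$ \cite{Fed70}. For a smooth uniformly elliptic integrand it is $\H^{n-3}$-negligible \cite{ASS}.

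Consider a point outside the union of these finitely many sets. Any two of the boundaries through it are smooth there, and one lies on one side of the other. They solve the same elliptic equation, which does not depend on the orientation because the integrand is even. By the strong maximum principle they coincide near the point, so the point is regular for $V$. This proves the bounds on the singular set. If $H=\emptyset$ and $n\le7$, the support of $V$ is a compact smooth hypersurface and the multiplicity is constant on each component. Also $\MM(V)=m_0$, because $M$ is compact.

Statement (iii) follows from \eqref{decomposition} and the bound $d-2$ for the dimension of the singular set of area minimizing integral currents \cite{Alm} and of area minimizing chains modulo two \cite{Fed70}.
\end{proof}

In codimension two, a Whitney disc cannot in general be made disjoint from the surface, and Step 3 of Section \ref{s:formula} breaks down. The next example shows that the conclusion fails as well.

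\begin{proposition}\label{p:codim2}
For every $d\ge3$ there is a surface of codimension two in a flat manifold, and a sequence minimizing the area in its isotopy class, whose limit is not locally a sum of area minimizing cycles. The limit consists of four flat sheets, no two of them opposite, meeting along a $(d-1)$-dimensional torus.
\end{proposition}

\begin{proof}
Let $O:=(-1,1)\times\R^2$. Let $L_\infty\subset O$ be the union of the four segments joining the origin to $(-1,\pm1,0)$ and $(1,0,\pm1)$. Its length is $4\sqrt2$. Modify $L_\infty$ inside $B_{1/2}$ to obtain a union $L$ of two disjoint smooth arcs, hooked around each other in a simple clasp. One arc joins the two left ends and the other joins the two right ends.

The group $\pi_1(O\setminus L)$ is freely generated by two meridians. A large circle in a plane $\{x_1=s\}$ represents their commutator, so it is not contractible in $O\setminus L$.

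Let $\mathbb T$ be a flat $(d-1)$-torus of volume one, and set $U:=O\times\mathbb T$ and $\Sigma:=L\times\mathbb T$. Shrinking the clasp radially gives surfaces isotopic to $\Sigma$ that converge as varifolds to $L_\infty\times\mathbb T$, with areas tending to $4\sqrt2$. We show that this value is the infimum.

Let $\varphi\in\mathfrak D(U)$. For almost every $z\in\mathbb T$, the slice $L^z$ of $\varphi(\Sigma)$ by $O\times\{z\}$ is a smooth one-manifold that agrees with $L$ outside a compact set. Since the two components of $\varphi(\Sigma)$ are disjoint, $L^z$ consists of an arc joining the left ends, an arc joining the right ends, and finitely many closed curves.

Every plane $\{x_1=s\}$ with $|s|<1$ meets $L^z$. Otherwise a large circle in that plane would be contractible in $U\setminus\varphi(\Sigma)$. As the circle is fixed by $\varphi$, it would be contractible in $U\setminus\Sigma$, and hence in $O\setminus L$.

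Let $s$ be the maximum of $x_1$ on the left arc and $s'$ its minimum on the right arc. If $s<s'$, the projections of the closed curves cover $(s,s')$. With $h(t):=\sqrt{1+(1+t)^2}$ we get
\[
\H^1(L^z)\ge2h(s)+2h(-s')+2(s'-s)_+\ge2h(s)+2h(-s)\ge4\sqrt2 .
\]
Here we used that $0\le h'\le1$ on $[-1,1]$ and that $h$ is convex. By the coarea inequality, $\H^d(\varphi(\Sigma))\ge4\sqrt2$.

Suppose that $|L_\infty\times\mathbb T|$ had a decomposition \eqref{decomposition} near a point of $\{0\}\times\mathbb T$. By the constancy theorem, a nonzero $T^i$ would consist of two or four of the sheets, each with multiplicity one. Two of these sheets form a cycle, and they meet at an angle less than $\pi$. Rounding this corner decreases the area, which contradicts the minimality of $T^i$.
\end{proof}

\end{document}
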